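\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\proof{\par\noindent{\it Proof.\ }}
\def\qed{~\hfill$\Box$\medbreak}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\fa{{\mathfrak a}}\def\fg{{\mathfrak g}}\def\fh{{\mathfrak h}}
\def\fk{{\mathfrak k}}\def\fl{{\mathfrak l}}\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}\def\fp{{\mathfrak p}}\def\fq{{\mathfrak q}}
\def\fr{{\mathfrak r}}\def\fs{{\mathfrak s}}\def\fu{{\mathfrak u}}
\def\fZ{{\mathfrak Z}}\def\cS{{\mathcal S}}\def\cO{{\mathcal O}}
\def\Ad{{\rm Ad}}\def\Wh{{\rm Wh}}\def\supp{{\rm supp}\,}
\def\Re{{\rm Re}\,}\def\loc{{\rm loc}}
\def\ge{\varepsilon}\def\gf{\varphi}

\begin{document}
\title{A regularity theorem for Whittaker eigendistributions\\ on a reductive symmetric space}
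\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
In this paper we study eigendistributions of moderate growth on a reductive symmetric space $G/H$ which transform by a regular character of a maximal unipotent subgroup. We prove that they are locally integrable functions, for every symmetric space of a quasi-split group, and for arbitrary $G$ whenever $L^2(G/H)$ is tempered. Without a condition of this kind the assertion is false.

The model for this result is Harish-Chandra's regularity theorem for invariant eigendistributions on a group \cite{HC}. That theorem does not carry over to $H$-invariant eigendistributions on general symmetric spaces, see \cite{Sek}. Our result shows that its Whittaker counterpart does, to a large extent. On a group manifold, the distributions in question include the Bessel distributions, which take the place of characters in the Whittaker--Plancherel formula of Harish-Chandra and Wallach \cite{W}. In \cite{Bms}, van den Ban proves the Maass--Selberg relations belonging to that formula by means of ideas from symmetric spaces. His paper was our point of departure, although its main theorem will not be needed. On a general $G/H$ we obtain the relative Bessel distributions, the local spectral terms of Jacquet's relative trace formula.

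For a quasi-split group manifold, Baruch \cite{Bar1} showed that Bessel distributions are analytic on the open Bruhat cell. Aizenbud and Gourevitch \cite{AG} proved, for split $G$ and spherical $H$, that such eigendistributions cannot be supported in the complement of the open Borel orbits. Regularity theorems for Bessel and relative Bessel distributions were obtained by Baruch and Mao \cite{BM} and by Chai and Qi \cite{CQ}, for groups of type $A_1$ over $\R$ and $\C$. We know of no published result on local integrability for real groups of higher rank. In the group case the question is among the motivations of \cite{Li}; for $p$-adic groups it has been approached through Kloosterman sums, see \cite{Bar2,Chai,Miao,CCL}.

We turn to precise statements. Let $G$ be a non-compact group of the Harish-Chandra class with compact center (for general centers see Remark \ref{r: center}). Let $\sigma$ be an involution of $G$, let $H$ be an open subgroup of $G^\sigma$, and put $X=G/H$. Let $P=MAN$ be a minimal parabolic subgroup. We fix a unitary character $\chi$ of $N$ which is regular, i.e., non-trivial on each simple root space. A distribution $T$ on $X$ will be called a {\em Whittaker eigendistribution} if
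\begin{itemize}
\item $T(nx)=\chi(n)T(x)$ for all $n\in N$;
\item $T$ is annihilated by an ideal of finite codimension in the center $\fZ$ of $U(\fg)$;
\item $T$ has moderate growth, i.e., its pull-back to $G$ is continuous on Casselman's Schwartz space.
\end{itemize}
If $\pi$ is a Casselman--Wallach representation, $\xi$ a generalized Whittaker vector and $\eta$ a continuous $H$-invariant functional, then the relative Bessel distribution $gH\mapsto\eta(\pi(g)^{-1}\xi)$ has these properties.

For $x=gH$ put $\sigma_x=\Ad(g)\,\sigma\,\Ad(g)^{-1}$. Let $X'$ be the open set of $x$ for which $\sigma_x(\fp)$ is opposite to $\fp$. In Section \ref{s: cell} we shall define a cross section $Z$ for the action of $N$ on $X'$, with a measure $dz$ such that $dx=dn\,dz$, and continuous $N$-invariant functions $d,D\geq0$ on $X$. The function $d$ vanishes exactly on $X\setminus X'$ and plays the role of the Weyl discriminant.

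\begin{thm}\label{t: main}
Assume that $L^2(X)$ is tempered. Then there exist $p>1$ and $\ge>0$ such that the following holds for every Whittaker eigendistribution $T$.
\begin{enumerate}
\item[\rm(a)] $T$ is given by a function in $L^p_\loc(X)$, which is real analytic on $X'$.
\item[\rm(b)] For every $R>0$,
$\displaystyle\int_{Z\cap\{D<R\}}|T(z)|^2\,d(z)^{-2\ge}\,dz<\infty.$
\end{enumerate}
\end{thm}

\begin{thm}\label{t: qs}
If $G$ is quasi-split, then for every $H$ all Whittaker eigendistributions on $G/H$ belong to $L^p_\loc(G/H)$, for some $p>1$. They all vanish unless $L^2(G/H)$ is tempered.
\end{thm}

Assertion (b) takes the place of Harish-Chandra's local boundedness of normalized characters. By (a), the value of $T$ on a test function depends only on the twisted orbital integrals of that function over the $N$-orbits in $X'$. Theorem \ref{t: qs} covers the spaces $G_\C/G_\R$, as well as ${\rm GL}(n,\C)/{\rm U}(k,l)$, ${\rm GL}(n,\R)/{\rm O}(k,l)$ and ${\rm GL}(2n,\R)/{\rm GL}(n,\R)^2$. Theorem \ref{t: main} also applies to every group manifold, quasi-split or not. We do not determine the best exponent $p$, and we do not treat distributions without a growth condition.

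In Section \ref{s: cell} we prove an inequality which relates $\chi$ to the stabilizers of points far out in $X$. It is used in Section \ref{s: decay} to show that an equivariant distribution supported where $D$ is bounded becomes rapidly decreasing after smoothing. The argument rescales $\chi$ by a one-parameter subgroup of $A$, a device going back to Rodier \cite{Rod}.

In Sections \ref{s: conv} and \ref{s: orbital} we obtain a power saving for orbital integrals, in the mean square. It comes from Parseval's identity in the scaling parameter of $\chi$. The convergence lemma on which it rests has close relatives in \cite[\S6.3]{SV} and \cite[App.~B]{BP}.

In Section \ref{s: average} we write every Whittaker vector as a regularized $N$-average of smooth vectors. This is a real analogue of the stable integrals of Lapid and Mao \cite{LM}. The theorems are proved in Section \ref{s: proof}; the idea of comparing Bessel functions with orbital integrals is Baruch's \cite{Bar2}. Finally, Section \ref{s: dS} shows that local integrability fails on de Sitter space as soon as its $L^2$-space ceases to be tempered.

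\section{Notation and preliminaries}\label{s: prelim}
The letters $C$ and $b$ stand for positive constants whose values may change from line to line.

Let $\theta$ be a Cartan involution commuting with $\sigma$, with fixed group $K$, and write $\fg=\fk\oplus\fs=\fh\oplus\fq$ for the eigenspace decompositions. We may assume that $G=KAN$ is an Iwasawa decomposition. Put $\bar P=MA\bar N=\theta P$, and let $\Delta$ be the set of simple roots of $\fa$ in $\fn$. Fix a symmetric bilinear form $B$ on $\fg$, invariant under $G$, $\theta$ and $\sigma$, such that $-B(\cdot,\theta\,\cdot)$ is an inner product. Both forms are extended to exterior powers.

Let $\|g\|$ be the operator norm of $\Ad(g)$. If $\fa_{\rm q}$ is maximal abelian in $\fs\cap\fq$, then $G=KA_{\rm q}H$. For $x=kaH$ with $k\in K$ and $a\in A_{\rm q}$ we have
\begin{equation}\label{e: polar}
\sigma_x=\Ad(k)\Ad(a^2)\,\sigma\,\Ad(k)^{-1}.
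\end{equation}
Hence the operator norm $\|x\|:=\|\sigma_x\|$ equals $\|ka\|^2$. It is a proper $K$-invariant function on $X$, and $\|gx\|\leq\|g\|^2\|x\|$.

The Schwartz spaces $\cS(G)$ and $\cS(X)$ are defined by the seminorms
$$\|\gf\|_k=\max_u\,\sup_y\,\|y\|^k|L_u\gf(y)|,$$
where $u$ runs over a basis of the elements of order at most $k$ in $U(\fg)$. Integration over $H$ gives a continuous map $\gf\mapsto\gf_X$ from $\cS(G)$ to $\cS(X)$, which maps $C_c^\infty(G)$ onto $C_c^\infty(X)$. For a distribution $S$ on $X$ put
$$\|S\|_{-k}=\sup\{|S(\gf_X)|:\gf\in C_c^\infty(G),\ \|\gf\|_k\leq1\}.$$
Moderate growth means that $\|S\|_{-k}<\infty$ for some $k$. The space of such $S$ with $S(nx)=\chi(n)S(x)$ is denoted by $\cS'(X)_\chi$. We write $f^\vee(g)=f(g^{-1})$ and $(f*S)(x)=\int_Gf(g)S(g^{-1}x)\,dg$.

Write $\chi=e^{i\Psi}$ with $\Psi:N\to\R$ a homomorphism. Let $\psi\in\fg^*$ be equal to $d\Psi(e)$ on $\fn$ and to zero on $\bar\fp$. Define $Y_0\in\fa$ by $\alpha(Y_0)=1$ for all $\alpha\in\Delta$, and put $a_s=\exp(\log s\;Y_0)$ and $h=2\rho(Y_0)$. Then
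\begin{equation}\label{e: scale}
\Psi(a_sna_s^{-1})=s\Psi(n),\qquad d(a_sna_s^{-1})=s^h\,dn\qquad(s>0).
\end{equation}

By a Casselman--Wallach representation $(\pi,V)$ we mean a smooth admissible Fr\'echet representation of moderate growth and finite length, see \cite[Ch.~11]{Wrrg}, \cite{BKr}. The algebra $\cS(G)$ acts on it. Let $V^{-\infty}\supset V$ be the continuous dual of its contragredient. By $\xi\mapsto(\gf\mapsto\pi(\gf)\xi)$ this space is identified with that of the continuous $G$-equivariant linear maps $C_c^\infty(G)\to V$. We put
$$\Wh(V)=\{\xi\in V^{-\infty}:\pi(n)\xi=\chi(n)^{-1}\xi\ \ (n\in N)\}.$$

For $\zeta\in\widehat M$ and $\lambda\in\fa_\C^*$ let $(\pi_\lambda,I(\zeta,\lambda))$ be the left regular representation on the smooth functions $v:G\to H_\zeta$ with $v(gma\bar n)=a^{\rho-\lambda}\zeta(m)^{-1}v(g)$. It is paired with $I(\zeta^*,-\lambda)$ by integration over $K$ or, equivalently, over $N$. Every irreducible $V$ is a quotient of some $I(\zeta,\lambda)$. We shall use the following results, see \cite[Thm.~15.4.1]{Wrrg}, \cite{Bunitemp} and \cite[\S\S6--8]{CHM}.

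\begin{prop}\label{p: jacquet}
\begin{enumerate}
\item[\rm(a)] For each $u\in H_\zeta$ there is a unique $j(\zeta,\lambda,u)\in\Wh(I(\zeta,\lambda))$ which on $N$ is given by $n\mapsto\chi(n)u$. These vectors exhaust $\Wh(I(\zeta,\lambda))$. In the compact picture they are entire in $\lambda$, of locally bounded order as distributions. For $\Re\lambda$ strictly dominant they are integrable functions on $K$.
\item[\rm(b)] The functor $\Wh$ is exact on Casselman--Wallach representations.
\end{enumerate}
\end{prop}

If $Q\supset P$ is a proper parabolic subgroup, let $e_Q$ be a unit vector in the top exterior power of $\fn_Q$. The function $\mu(n)=|\Ad(n)\theta e_P|^{-1/2}$ on $N$ satisfies
\begin{equation}\label{e: mu}
0<\mu\leq1,\qquad\|n\|\leq C\mu(n)^{-b},\qquad\int_N\mu^{1+t}\,dn<\infty\quad(t>0).
\end{equation}
The normalized $K$-fixed vector of $I(1,-z\rho)$ restricts to $\mu^{1+z}$ on $N$. Harish-Chandra's function $\Xi$ satisfies $\Xi(g)\geq C^{-1}\|g\|^{-b}$ and, for $n\in N$ and $t>0$,
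\begin{equation}\label{e: Xi}
\Xi(n)=\int_N\mu(nn')\mu(n')\,dn',\qquad\int_N\Xi(n)\|n\|^{-t}\,dn<\infty.
\end{equation}
If $L^2(X)$ is tempered, then by \cite{CHH} every $K$-invariant $\phi\geq0$ in $L^2(X)$ satisfies
\begin{equation}\label{e: CHH}
\int_X\phi(gx)\phi(x)\,dx\leq\Xi(g)\,\|\phi\|^2_{L^2}\qquad(g\in G).
\end{equation}
Temperedness of $L^2(X)$ depends only on the pair $(\fg,\fh)$. We need the following theorem of Benoist and Kobayashi \cite[Thm.~1.1 and \S2]{BK}, in its infinitesimal form.

\begin{prop}\label{p: BK}
If the elements of $\fq$ with abelian centralizer in $\fh$ are dense in $\fq$, then $L^2(X)$ is tempered. If $L^2(X)$ is tempered, then the elements of $\fq$ with amenable centralizer in $\fh$ are dense in $\fq$.
\end{prop}

\section{The open cell and the stabilizers at infinity}\label{s: cell}
For a proper parabolic subgroup $Q\supset P$ we define $d_Q(x)=|B(\sigma_xe_Q,e_Q)|$. Then
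\begin{equation}\label{e: dQ}
d_Q(manx)=a^{-4\rho_Q}d_Q(x)\qquad(man\in P).
\end{equation}
Put $d=d_P$ and $D=\sum_Qd_Q$. The form $B$ pairs $\sigma_x(\fn)$ perfectly with $\fn$ if and only if $\sigma_x(\fp)$ is opposite to $\fp$. Thus $X'=\{d\neq0\}$.

For $x\in X'$ there is a unique $\nu(x)\in N$ with $\sigma_x(\fp)=\Ad(\nu(x))\bar\fp$. The map $\nu$ is smooth, and $\nu(nx)=n\nu(x)$. Therefore $Z:=\nu^{-1}(e)$ is a submanifold, and the action map $N\times Z\to X'$ is a diffeomorphism. The invariant measure of $X$ takes the form $dn\,dz$. The group $A$ preserves $Z$ and multiplies $dz$ by a character.

\begin{lemma}\label{l: proper}
Let $k=\dim\fn$. For $x\in X'$ and $n\in N$,
$$\|n\|\leq C\left(\|x\|^k\,\|nx\|^k\,d(x)^{-2}\right)^b.$$
\end{lemma}
\proof
The vector $\sigma_xe_P$ is a multiple of $\Ad(\nu(x))\theta e_P$. Pairing with $e_P$ shows that the factor is $\pm d(x)$. Hence $\mu(\nu(x))^{-2}\leq\|x\|^k/d(x)$. Now apply (\ref{e: mu}) to both factors of $n=\nu(nx)\nu(x)^{-1}$.
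\qed

\begin{lemma}\label{l: d integrable}
Assume that $L^2(X)$ is tempered. There exist $\ge_1,r>0$ such that
$\int_X\|x\|^{-r}(1+d(x)^{-\ge_1})\,dx<\infty$. In particular, $X\setminus X'$ has measure zero.
\end{lemma}
\proof
Let $\fl$ be the centralizer of $\fa_{\rm q}$ in $\fg$, and $\fl_{\rm n}$ the sum of its non-compact simple ideals. Since $\fl\cap\fs\cap\fq=\fa_{\rm q}$ is central in $\fl$, we have $\fl_{\rm n}\cap\fs\subset\fh$, hence $\fl_{\rm n}\subset\fh$. It follows that $[\fl_{\rm n},\fl\cap\fq]\subset\fl_{\rm n}\cap\fq=0$. For regular $Y\in\fa_{\rm q}$ we have $[\fh,Y]+\fl\cap\fq=\fq$, so that $\Ad(H)(\fl\cap\fq)$ has interior points in $\fq$. By Proposition \ref{p: BK} we must have $\fl_{\rm n}=0$. The parabolic subalgebra defined by $Y$ is therefore minimal, and $\sigma$ maps it to its opposite. As it is conjugate to $\fp$, we find that $X'\neq\emptyset$.

Since $G=PK$ and $M$ meets every component of $K$, it now follows from (\ref{e: dQ}) that the analytic function $k\mapsto d(kH)^2$ does not vanish identically on any component of $K$. Hence $d(kH)^{-\ge_1}$ is integrable over $K$ for some $\ge_1>0$. By (\ref{e: dQ}) again, $\|g\|^{-2r}(1+d(gH)^{-\ge_1})$ is integrable over $G$ for large $r$. Finally, $\int_H\|gh\|^{-2r}dh\geq C^{-1}\|gH\|^{-r}$, as one sees by choosing $g$ with $\|g\|^2=\|gH\|$.
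\qed

The Lie algebra $\fh_x$ of the stabilizer of $x$ is the fixed space of $\sigma_x$. Its position relative to $\chi$ is measured by
$$\gamma(x)=\max\{\psi(Y):Y\in\fh_x,\ |Y|\leq1\}.$$
The next result holds for every $X$.

\begin{prop}\label{p: escape}
There exists $c>0$ such that $\gamma(x)\geq c$ for all $x\in X$ with $c\|x\|\geq1+D(x)$.
\end{prop}
\proof
If not, there are $x_i=k_ia_iH$, with $k_i\in K$ and $a_i\in A_{\rm q}$, such that $\gamma(x_i)\to0$ and $(1+D(x_i))/\|x_i\|\to0$. After passing to a subsequence we may assume that $k_i\to k$, and that $a_i^\beta$ converges in $[0,\infty]$ for every root $\beta$ of $\fa_{\rm q}$. Let $\fu$ be the sum of the root spaces $\fg_\beta$ with $a_i^\beta\to\infty$. It is the nilradical of a parabolic subalgebra $\fr$. It is non-zero because $\|x_i\|\to\infty$, and $\sigma\theta\fu=\fu$.

For $Y\in\fg_\beta\subset\fu$, the element
$$a_i^{-\beta}\Ad(k_ia_i)(Y+\sigma Y)=\Ad(k_i)(Y+a_i^{-2\beta}\sigma Y)$$
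belongs to $\fh_{x_i}$ and converges to $\Ad(k)Y$. Hence $\psi$ vanishes on $\Ad(k)\fu$.

By the Bruhat decomposition, $\Ad(k)\fr=\Ad(n)\fr'$ with $n\in N$ and $\fr'$ a parabolic subalgebra containing $\fm+\fa$. Let $\fu'$ be the nilradical of $\fr'$. As $\psi|_\fn$ is $N$-invariant, $\psi$ vanishes on $\fn\cap\fu'$. By the regularity of $\chi$, the algebra $\fu'$ contains no simple root space. Hence $\fr'$ contains $\fg_{-\alpha}$ for all $\alpha\in\Delta$, so that $\fu'=\bar\fn_Q$ for a proper parabolic subgroup $Q\supset P$. Let $w$ be a unit vector in the top exterior power of $\fu$, and put $e=\Ad(k)^{-1}e_Q$. Since $\Ad(k)\fu=\Ad(n)\bar\fn_Q$ and $n$ fixes $e_Q$, we have $B(e,w)\neq0$.

Let $t_i$ be the determinant of $\Ad(a_i^2)$ on $\fu$. All eigenvalues of $\Ad(a_i^2)$ on $\fu$ tend to infinity, and the remaining eigenvalues on $\fg$ stay bounded. It follows that $t_i\geq\|x_i\|$ for large $i$. It also follows that, on the exterior power of degree $\dim\fu$, the operator $t_i^{-1}\Ad(a_i^2)$ converges to the orthogonal projection $v\mapsto\pm B(v,\theta w)w$. Using (\ref{e: polar}) and $\sigma\theta w=\pm w$ we obtain
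$$t_i^{-1}d_Q(x_i)\longrightarrow|B(\sigma e,\theta w)\,B(w,e)|=B(e,w)^2>0.$$
This contradicts $D(x_i)/\|x_i\|\to0$.
\qed

\begin{lemma}\label{l: dichotomy}
If $G$ is quasi-split and $L^2(X)$ is not tempered, then $\inf_X\gamma>0$.
\end{lemma}
\proof
Write $\psi=B(Y_\psi,\cdot)$. As $G$ is quasi-split and $\chi$ regular, $Y_\psi$ is a regular nilpotent element of $\fg_\C$. Moreover, $\gamma(gH)$ is the distance from $Y_\psi$ to $\Ad(g)\fq$. The regular elements of $\fg_\C$ form an invariant Zariski open set. If $\inf\gamma=0$, this set meets $\fq$, hence does so in a dense subset. Regular elements have abelian centralizers, so $L^2(X)$ is then tempered by Proposition \ref{p: BK}.
\qed

\section{Rapid decay after smoothing}\label{s: decay}
In this section $X$ is arbitrary. We use a right Haar measure $d\bar p$ on $\bar P$. The pull-back of any $S\in\cS'(X)_\chi$ under $(n,\bar p)\mapsto n\bar py$ is the tensor product of $\chi$ and a distribution on $\bar P$. The latter is denoted by $\bar p\mapsto S(\bar py)$.

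\begin{lemma}\label{l: local}
Let $c>0$. There is a neighborhood $\cO$ of $e$ in $\bar P$ with the following property. For every $k$ there exists $b$, and then for every $l$ there exist $C$ and $r$, such that
$$\Big|\int_{\bar P}S(a_s\bar pa_s^{-1}y)\,\phi(\bar p)\,d\bar p\,\Big|\leq C\,\|S\|_{-k}\,\|\phi\|_{C^r}\,(s\|y\|)^b\,s^{-l}$$
for all $S\in\cS'(X)_\chi$ and $\phi\in C_c^\infty(\cO)$, and all $y\in X$ and $s\geq1$ with $\gamma(a_s^{-1}y)\geq c$.
\end{lemma}
\proof
Write $y=g_0H$ with $\|g_0\|^2=\|y\|$. The distribution $U(g)=S(a_sga_s^{-1}y)$ on $G$ arises from the pull-back of $S$ by translations over $a_s$ and $a_s^{-1}g_0$. On a fixed compact set it therefore has order at most $k$, with constant $C\|S\|_{-k}(s\|y\|)^b$. By (\ref{e: scale}), $U(n\bar p)=e^{is\Psi(n)}U_0(\bar p)$ on $N\bar P$. Fix $\vartheta\in C_c^\infty(N)$ of integral $1$ and test $U$ against $\vartheta(n)e^{-is\Psi(n)}\phi(\bar p)$. For $\phi$ with support in a fixed compact set this gives
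\begin{equation}\label{e: U0}
|U_0(\phi)|\leq C\,\|S\|_{-k}\,(s\|y\|)^b\,\|\phi\|_{C^k}.
\end{equation}

Choose $Y$ in the stabilizer algebra of $a_s^{-1}y$ with $|Y|\leq1$ and $\psi(Y)\geq c$. The right derivative of $U$ along $Y$ vanishes. Let $E_Y$ be the vector field on $\bar P$ whose value at $\bar p$ is the right translate over $\bar p$ of the $\bar\fp$-component of $\Ad(\bar p)Y\in\fn\oplus\bar\fp$. Since $n\bar p\exp tY=n\exp(t\Ad(\bar p)Y)\bar p$, we find
$$is\,\psi(\Ad(\bar p)Y)\,U_0+E_YU_0=0.$$
Take $\cO$ so small that $\|\Ad(\bar p)-I\|\leq c/(2|\psi|)$ on it. Then $\psi(\Ad(\bar p)Y)\geq c/2$ on $\cO$. Hence $U_0=s^{-1}E'U_0$ on $\cO$, for a vector field $E'$ whose coefficients, with all their derivatives, are bounded independently of $Y$. Apply this identity $l$ times, integrate by parts, and use (\ref{e: U0}).
\qed

\begin{thm}\label{t: decay}
\begin{enumerate}
\item[\rm(a)] Let $\Omega\subset G$ be compact, $R>0$ and $k,l\in{\mathbb N}$. There exist $C$ and $r$ such that
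$$\|f*S\|_l\leq C\,\|f\|_{C^r}\,\|S\|_{-k}$$
for all $f\in C^\infty(G)$ with support in $\Omega$, and all $S\in\cS'(X)_\chi$ with support in $\{D\leq R\}$.
\item[\rm(b)] If $\inf_X\gamma>0$, then $\cS'(X)_\chi=0$.
\end{enumerate}
\end{thm}
\proof
Left derivatives of $f*S$ fall on $f$, so it suffices to estimate $(f*S)(x)$. By a partition of unity, replacing $x$ by finitely many fixed translates, we may assume that $f^\vee$ has its support in a fixed compact subset of $N\bar P$. Then
$$(f*S)(x)=\int_{\bar P}S(\bar px)F(\bar p)\,d\bar p,\qquad F(\bar p)=\int_N\chi(n)f^\vee(n\bar p)\,dn.$$
The support of $F$ lies in a fixed compact set $\Omega_0\subset\bar P$. Suppose that $s\geq1$ and $c>0$ are such that
\begin{equation}\label{e: hyp}
\gamma(a_s^{-1}y)\geq c\qquad\mbox{for all }y\in\supp S\cap\Omega_0x.
\end{equation}
We claim that for every $l$, with $b$ independent of $l$,
\begin{equation}\label{e: claim}
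|(f*S)(x)|\leq C\,\|f\|_{C^r}\,\|S\|_{-k}\,(s\|x\|)^b\,s^{-l}.
\end{equation}

Substitute $a_s\bar pa_s^{-1}$ for $\bar p$ in the integral. Up to a power of $s$ it becomes the pairing of $S_s(\bar p)=S(a_s\bar pa_s^{-1}x)$ with $F_s(\bar p)=F(a_s\bar pa_s^{-1})$. Now $\Ad(a_s)$ has norm at most $1$ on $\bar\fp$. Hence the derivatives of $F_s$ along right invariant vector fields are bounded by those of $F$, uniformly in $s$.

Let $\cO$ be as in Lemma \ref{l: local}. Choose a neighborhood $\cO_1$ of $e$ with $\cO_1\cO_1^{-1}\subset\cO$, and $\vartheta\in C_c^\infty(\cO_1)$ with $\int\vartheta(\bar p_1^{-1})\,d\bar p_1=1$. Then $F_s$ is the integral over $\bar p_1\in\bar P$ of the functions $F_{s,\bar p_1}(\bar p)=F_s(\bar p)\vartheta(\bar p\bar p_1^{-1})$. These vanish unless $\bar p_1$ lies in a set of measure at most $Cs^b$.

If $S_s(F_{s,\bar p_1})\neq0$, choose $\bar p_2$ in the intersection of the two supports. The function $\phi(\bar p)=F_{s,\bar p_1}(\bar p\bar p_2)$ has support in $\cO$, and $\|\phi\|_{C^r}\leq C\|f\|_{C^r}$. The point $y=a_s\bar p_2a_s^{-1}x$ belongs to $\supp S\cap\Omega_0x$, and $S_s(F_{s,\bar p_1})$ is the integral estimated in Lemma \ref{l: local}. This proves (\ref{e: claim}).

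In case (b), condition (\ref{e: hyp}) holds for all $s$. Letting $s\to\infty$ we find $f*S=0$ for all $f$, hence $S=0$.

In case (a), there is $b_1>0$, depending only on $G$, such that all $y\in\supp S\cap\Omega_0x$ satisfy
$$D(a_s^{-1}y)\leq s^{b_1}R,\qquad\|a_s^{-1}y\|\geq C^{-1}s^{-b_1}\|x\|.$$
Take $s=\|x\|^{1/(3b_1)}$. By Proposition \ref{p: escape}, condition (\ref{e: hyp}) holds when $\|x\|$ is large, and (\ref{e: claim}) gives decay of any prescribed order. For bounded $\|x\|$ the estimate is obvious.
\qed

Let $\delta^s$ denote the measure $e^{is\Psi(n)}dn$ on $N$, viewed as a distribution on $G$.

\begin{cor}\label{c: schwartz}
For $\gf,f\in C_c^\infty(G)$ and $s\in\R\setminus\{0\}$, the function $\gf*\delta^s*f$ belongs to $\cS(G)$. It depends continuously on $\gf$ and on $s$.
\end{cor}
\proof
View $G$ as the symmetric space $(G\times G)/{\rm diag}(G)$. The distribution $\delta^{\pm1}$ has moderate growth and transforms by a regular character of $N\times N$. Its support is a single $N\times N$-orbit, on which $D$ is constant. Apply Theorem \ref{t: decay}(a) to the test function $\gf\otimes f^\vee$. The dependence on $s$ follows from this, since by (\ref{e: scale}) the measure $\delta^{\pm s}$, for $s>0$, is $s^{-h}$ times the conjugate of $\delta^{\pm1}$ by $a_s^{-1}$.
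\qed

\section{A convergence lemma}\label{s: conv}
The function $\Xi$ just fails to be integrable over $N$. A cutoff in the single variable $\Psi(n)$ makes it integrable with a margin. Put
\begin{equation}\label{e: kappa}
\kappa(y)=\frac1{1+y^2}=\frac12\int_\R e^{-|s|}e^{isy}\,ds.
\end{equation}

\begin{lemma}\label{l: conv}
There exists $0<t<1$ such that $\int_N\Xi(n)^{1-t}\,\kappa(\Psi(n))\,dn<\infty$.
\end{lemma}
\proof
For $\Re z>0$ and $s\neq0$ put $J(z,s)=\int_N\mu(n)^{1+z}e^{is\Psi(n)}\,dn$. Let ${\bf 1}$ be the $K$-fixed vector of $I(1,-z\rho)$. For $s>0$, (\ref{e: scale}) gives
$$J(z,s)=s^{(z-1)h/2}\,\langle j(1,z\rho,1),\pi_{-z\rho}(a_s){\bf 1}\rangle,$$
and $J(z,-s)=\overline{J(\bar z,s)}$. By Proposition \ref{p: jacquet}(a), $J$ is entire in $z$, and
$$|J(z,s)|\leq C\max(|s|,|s|^{-1})^b\qquad(|z-1|\leq2).$$
On the disc $|z-1|\leq1-\tau$, where $0<\tau<1$, it is bounded independently of $s$, by (\ref{e: mu}). Apply Hadamard's three circles theorem with the radii $1-\tau$, $1+\tau$ and $2$. For sufficiently small $\tau$ it yields
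$$|J(z,s)|\leq C\max(|s|,|s|^{-1})^{1/3}\qquad(|z-1|\leq1+\tau).$$
Consequently, $\Lambda(z)=\frac12\int_\R e^{-|s|}J(z,s)J(z,-s)\,ds$ is holomorphic for $|z-1|<1+\tau$. If in addition $\Re z>0$, then by (\ref{e: kappa}),
\begin{equation}\label{e: Lambda}
\Lambda(z)=\int_N\int_N\big(\mu(nn')\mu(n')\big)^{1+z}\,\kappa(\Psi(n))\,dn'\,dn.
\end{equation}

We now use Landau's positivity argument. Since $\mu\leq1$, the integrand is a power series in $1-z$ with non-negative coefficients. The integrals of these coefficients are the Taylor coefficients of $\Lambda$ at $z=1$. By monotone convergence, the integral in (\ref{e: Lambda}) is therefore finite for $z=-\tau/2$.

By (\ref{e: mu}), $\|n\|\leq\|nn'\|\|n'\|\leq C(\mu(nn')\mu(n'))^{-b}$. In view of (\ref{e: Xi}) we conclude that $\Xi(n)\|n\|^{\tau/(2b)}\kappa(\Psi(n))$ is integrable over $N$. The lemma follows from the polynomial lower bound for $\Xi$.
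\qed

\section{Orbital integrals}\label{s: orbital}
Throughout this section $L^2(X)$ is assumed to be tempered. For $\ge\in\R$ and a measurable function $F$ on $Z$ we put
$$|F|_\ge=\Big(\int_Z|F(z)|^2\,d(z)^{-2\ge}\,dz\Big)^{1/2}.$$
The same notation is used for functions on $X'$, after restriction to $Z$. For a compact set $\Omega\subset X$, let $v_\Omega(z)=\int_N1_\Omega(nz)\,dn$.

\begin{lemma}\label{l: compare}
Let $\ge>0$. There exists $p>1$ such that for every compact $\Omega\subset X$:
\begin{enumerate}
\item[\rm(a)] $|v_\Omega|_{-\ge}<\infty$;
\item[\rm(b)] $\|F\|_{L^p(\Omega)}\leq C|F|_\ge$ for all measurable $F$ on $X'$ with $|F|$ invariant under $N$.
\end{enumerate}
\end{lemma}
\proof
By Lemma \ref{l: proper}, if $x$ and $nx$ belong to $\Omega\cap X'$, then $\|n\|\leq Cd(x)^{-b}$, with $b$ independent of $\Omega$. Using (\ref{e: CHH}) and (\ref{e: Xi}) we find, for every $t>0$,
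$$\int_Zv_\Omega^2\,d^{\,t}\,dz=\int_N\int_X1_\Omega(nx)1_\Omega(x)\,d(x)^t\,dx\,dn\leq C\int_N\Xi(n)\|n\|^{-t/b}\,dn<\infty.$$
This proves (a). The same bound for $\|n\|$ gives $v_\Omega\leq Cd^{-b'}$, with $b'$ independent of $\Omega$. Let $1<p<2$ and $q=2/(2-p)$. By H\"older's inequality,
$$\int_\Omega|F|^p\,dx=\int_Z|F|^pv_\Omega\,dz\leq C\,|F|_\ge^p\Big(\int_Zv_\Omega^2\,d^{\,\ge pq-b'(q-2)}\,dz\Big)^{1/q}.$$
The exponent of $d$ is positive for $p$ close to $1$.
\qed

For $W\in\cS(X)$ and $s\in\R$ we define the orbital integral
$$O^s_W(x)=\int_Ne^{-is\Psi(n)}\,W(nx)\,dn\qquad(x\in X').$$
By Lemma \ref{l: proper} it converges absolutely and locally uniformly on $X'$. We write $O_W=O_W^1$; then $O_W(nx)=\chi(n)O_W(x)$. From (\ref{e: scale}) we obtain
\begin{equation}\label{e: O scale}
O_W^s(x)=s^{-h}\,O_{L(a_s)W}(a_sx)\qquad(s>0).
\end{equation}

\begin{thm}\label{t: orbital}
There exist $\ge>0$ and $k,C$ such that $|O_W|_\ge\leq C\|W\|_k$ for all $W\in\cS(X)$.
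\end{thm}
\proof
Let $\ge_1,r$ be as in Lemma \ref{l: d integrable}, with $r$ an integer, and let $t$ be as in Lemma \ref{l: conv}. Put $\ge=t\ge_1/2$ and $\phi(x)=\|x\|^{-r}\leq1$. By H\"older's inequality and (\ref{e: CHH}),
$$\int_X\phi(nx)\phi(x)\,d(x)^{-2\ge}dx\leq\Big(\int_X\phi(nx)\phi(x)\,dx\Big)^{1-t}\Big(\int_X\phi\,d^{-\ge_1}dx\Big)^t\leq C\,\Xi(n)^{1-t}.$$
For $z\in Z$, (\ref{e: kappa}) gives the Parseval identity
$$\frac12\int_\R e^{-|s|}\,|O^s_W(z)|^2\,ds=\int_N\int_N\kappa(\Psi(n))\,W(nn'z)\,\overline{W(n'z)}\,dn'\,dn.$$
Integrate this against $d(z)^{-2\ge}dz$. Since $|W|\leq C\|W\|_r\,\phi$, Lemma \ref{l: conv} shows that
$$\int_\R e^{-|s|}\,|O^s_W|_\ge^2\,ds\leq C\|W\|_r^2.$$
Translation by $a_s$ multiplies the norm $|\cdot|_\ge$ by a power of $s$. By (\ref{e: O scale}) we therefore have
\begin{equation}\label{e: mean}
\int_0^1\big|O_{L(\exp\tau Y_0)W}\big|_\ge^2\;d\tau\leq C\|W\|_r^2.
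\end{equation}
For fixed $z$, the function $\omega(\tau)=O_{L(\exp\tau Y_0)W}(z)$ is $C^1$, and $\omega'$ is the corresponding function for $L_{Y_0}W$. Now $|\omega(0)|^2\leq2\int_0^1(|\omega|^2+|\omega'|^2)\,d\tau$. Integrate this over $Z$ and apply (\ref{e: mean}) to $W$ and to $L_{Y_0}W$.
\qed

From now on $\ge$ is fixed as in this theorem, and $p$ as in Lemma \ref{l: compare}. By (\ref{e: O scale}), the map $s\mapsto O^s_W$ is continuous from $(0,\infty)$ to $L^1_\loc(X)$. We can now identify the push-forward to $X$ of the functions of Corollary \ref{c: schwartz}.

\begin{lemma}\label{l: push}
For $f,\gf\in C_c^\infty(G)$ and $W\in C_c^\infty(X)$,
$$\int_XW\,(f^\vee*\delta^{-1}*\gf)_X\,dx=\int_XO_{f*W}\;\gf_X\,dx.$$
\end{lemma}
\proof
Replace $\delta^{-1}$ by $\delta^{-s}$ and $O$ by $O^s$. Both sides then become continuous functions of $s>0$. It suffices to compare their integrals against an arbitrary $\beta\in C_c^\infty(0,\infty)$. Put $\hat\beta(y)=\int\beta(s)e^{-isy}ds$. After carrying out the integration over $s$ first, both sides are iterated versions of
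$$\int_N\int_G\int_G\hat\beta(\Psi(n))\,f(g')\,W(g'^{-1}ngH)\,\gf(g)\,dg\,dg'\,dn.$$
By (\ref{e: CHH}), the integral of the absolute value over $G\times G$ is at most $C\,\Xi(n)\kappa(\Psi(n))$. Hence Fubini's theorem applies, by Lemma \ref{l: conv}.
\qed

\section{Whittaker vectors as averages}\label{s: average}
Let $(\pi,V)$ be a Casselman--Wallach representation, $v\in V$ and $f\in C_c^\infty(G)$. By Corollary \ref{c: schwartz} there is a unique $\Pi(f,v)\in V^{-\infty}$ such that
$$\pi(\gf)\,\Pi(f,v)=\pi(\gf*\delta^1*f)\,v\qquad(\gf\in C_c^\infty(G)).$$
It belongs to $\Wh(V)$, and it is functorial in $(V,v)$. One should think of it as the regularized integral $\int_N\chi(n)\pi(n)\pi(f)v\,dn$.

\begin{prop}\label{p: average}
The vectors $\Pi(f,v)$ span $\Wh(V)$.
\end{prop}
\proof
First let $V=I(\zeta,\lambda)$. In the compact picture, fix $v$ with support in the open cell $N\bar P/\bar P$. Let $f$ have support so close to $e$ that $(\supp f)(\supp v)$ lies in this cell as well. Then
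$$u_\lambda=\int_N\chi(n)^{-1}(\pi_\lambda(f)v)(n)\,dn\in H_\zeta$$
is entire in $\lambda$. We claim that $\Pi(f,v)=j(\zeta,\lambda,u_\lambda)$. After application of $\pi_\lambda(\gf)$, both sides are entire in $\lambda$. So we may assume that $\Re\lambda$ is strictly dominant.

The $K$-fixed vector $\omega$ of $I(1,-\Re\lambda)$ is then integrable over $N$. The norm of $w\in I(\zeta,\lambda)$ in $L^1(K)$ equals $\int_N|w|\,\omega\,dn$. Hence
$$\int_N\|\pi_\lambda(n)w\|_{L^1(K)}\,dn=\int_N|w|\,dn\;\int_N\omega\,dn.$$
For $w=\pi_\lambda(g)v$ with $g\in\supp f$ this is bounded. Therefore the integral of $\gf(g')\chi(n)f(g)\pi_\lambda(g'ng)v$ over $G\times N\times G$ converges absolutely in $L^1(K)$. It follows that $\Pi(f,v)$ is the integrable function $\int_N\chi(n)\pi_\lambda(n)\pi_\lambda(f)v\,dn$. Its restriction to $N$ is $\chi u_\lambda$, and the claim follows.

Now fix any $\lambda$. As $f$ approaches the Dirac measure, $u_\lambda$ tends to $\int_N\chi^{-1}v\,dn$, which can be any element of $H_\zeta$. Thus the vectors $u_\lambda$ span $H_\zeta$, and the result for $I(\zeta,\lambda)$ follows from Proposition \ref{p: jacquet}(a).

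If $V$ is irreducible, it is a quotient of some $I(\zeta,\lambda)$, and the result follows from Proposition \ref{p: jacquet}(b). In general we use induction on the length. Let $V''=V/V'$ be an irreducible quotient and $\xi\in\Wh(V)$. The image of $\xi$ in $\Wh(V'')$ is a finite sum $\sum\Pi(f_i,v_i'')$. Lift each $v_i''$ to $v_i\in V$. Then $\xi-\sum\Pi(f_i,v_i)$ belongs to $\Wh(V')$, where the induction hypothesis applies.
\qed

\section{Proof of the regularity theorems}\label{s: proof}
\begin{lemma}\label{l: rep}
Let $T$ be a Whittaker eigendistribution. There exist a Casselman--Wallach representation $(\pi,V)$, a vector $\xi\in\Wh(V)$ and a continuous $H$-invariant functional $\eta$ on $V$ such that
\begin{equation}\label{e: T}
T(\gf_X)=\eta(\pi(\gf^\vee)\xi)\qquad(\gf\in C_c^\infty(G)).
\end{equation}
\end{lemma}
\proof
Let $V=\cS(G)*T\subset C^\infty(X)$, with the quotient topology from $\cS(G)$. This is a smooth Fr\'echet representation of moderate growth, annihilated by an ideal of finite codimension in $\fZ$. The smooth functions on $X$ of a given $K$-type which are annihilated by such an ideal form a finite dimensional space, see \cite{Bfin}. Hence $V$ is admissible, and being $\fZ$-finite it has finite length. Define $\xi$ by $\pi(\gf)\xi=\gf*T$, and let $\eta$ be evaluation at $eH$.
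\qed

\begin{lemma}\label{l: analytic}
Every Whittaker eigendistribution is real analytic on $X'$.
\end{lemma}
\proof
Identify $T_x^*X$ with the $-1$ eigenspace of $\sigma_x$ by means of $B$. Let $Y\in T_x^*X$ be a common zero of the principal symbols of the operators annihilating $T$. The equations from $\fn$ give $Y\in\fp$, and those from $\fZ$ show that $Y$ is nilpotent. All elements of $\fm+\fa$ are semisimple, so $Y\in\fn$. Then $Y=-\sigma_xY\in\fn\cap\sigma_x(\fn)$, and this intersection is zero for $x\in X'$. Thus $T$ has empty analytic wave front set over $X'$.
\qed

\noindent{\it Proof of Theorem \ref{t: main}.\ }
By Lemma \ref{l: rep}, Proposition \ref{p: average} and linearity, we may assume that $T$ is given by (\ref{e: T}) with $\xi=\Pi(f,v)$. The function $W_v(gH)=\eta(\pi(g)^{-1}v)$ on $X$ satisfies $|W_v(x)|\leq C\|x\|^b$. Since $(\gf^\vee*\delta^1*f)^\vee=f^\vee*\delta^{-1}*\gf$, we have
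\begin{equation}\label{e: T2}
T(\gf_X)=\eta\big(\pi(\gf^\vee*\delta^1*f)v\big)=\int_XW_v\,(f^\vee*\delta^{-1}*\gf)_X\,dx.
\end{equation}

Fix $R>0$, and let $\gf$ be such that $\gf_X$ has its support in $\{D<R\}$. Put
$$\gf^\flat(z)=\int_N\chi(n)\gf_X(nz)\,dn\qquad(z\in Z).$$
By Lemma \ref{l: compare}(a), $|\gf^\flat|_{-\ge}<\infty$. Define a distribution $S$ on $X$ by
$$S(W)=\int_XO_W\,\gf_X\,dx=\int_ZO_W(z)\,\gf^\flat(z)\,dz.$$
It transforms under $N$ by the regular character $\chi^{-1}$. Its support lies in $\{D\leq R\}$, because $D$ is $N$-invariant. By Theorem \ref{t: orbital} and the Cauchy--Schwarz inequality, there exist $k$ and $C$, independent of $\gf$, with
$$\|S\|_{-k}\leq C\,|\gf^\flat|_{-\ge}.$$
Lemma \ref{l: push} says that $(f^\vee*\delta^{-1}*\gf)_X=f^\vee*S$. By Theorem \ref{t: decay}(a), each Schwartz seminorm of this function is bounded by a constant times $|\gf^\flat|_{-\ge}$. Inserting this in (\ref{e: T2}) we obtain
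$$|T(\gf_X)|\leq C_R\,|\gf^\flat|_{-\ge}.$$

By the Riesz representation theorem there is a function $F$ on $Z$, with $|F|_\ge<\infty$, such that $T(\gf_X)=\int_ZF\gf^\flat\,dz$ for all $\gf$ under consideration. Extend $F$ to $X'$ by $F(nz)=\chi(n)F(z)$. By Lemma \ref{l: compare}(b), $F\in L^p_\loc(X)$. Fubini's theorem now gives $T(\gf_X)=\int_XF\gf_X\,dx$. Thus $T=F$ on the open set $\{D<R\}$. These sets exhaust $X$. Together with Lemma \ref{l: analytic}, this proves (a) and (b).
\qed

\noindent{\it Proof of Theorem \ref{t: qs}.\ }
If $L^2(X)$ is tempered, apply Theorem \ref{t: main}. If not, then $\cS'(X)_\chi=0$ by Lemma \ref{l: dichotomy} and Theorem \ref{t: decay}(b).
\qed

\begin{rem}\label{r: center}\rm
If the center is not compact, write $G={}^\circ G\times A_G$, with $A_G$ the split component. Accordingly, $X$ is the product of a symmetric space ${}^\circ X$ of ${}^\circ G$ and a vector group. By $\fZ$-finiteness, a Whittaker eigendistribution on $X$ is a finite sum of products of Whittaker eigendistributions on ${}^\circ X$ with exponential polynomials. Hence Theorem \ref{t: main}(a) and Theorem \ref{t: qs} hold for all groups of the Harish-Chandra class.
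\end{rem}

\section{The example of de Sitter space}\label{s: dS}
Let $\ell\geq2$, $G={\rm SO}_0(\ell,1)$ and
$$X=\{x\in\R^{\ell+1}:x_1^2+\cdots+x_\ell^2-x_0^2=1\}.$$
The generic centralizers of Proposition \ref{p: BK} are $\mathfrak{so}(\ell-1)$ and $\mathfrak{so}(\ell-2,1)$, each occurring on an open subset of $\fq$. Thus $L^2(X)$ is tempered if and only if $\ell\leq3$. For this family the hypothesis of Theorem \ref{t: main} is exactly the right one.

\begin{prop}
If $\ell\geq4$, there is a Whittaker eigendistribution on $X$ which is not locally integrable.
\end{prop}
\proof
For generic $\lambda$, the representation $I(1,\lambda)$ is irreducible and has a non-zero continuous $H$-invariant functional $\eta$, see \cite{Bps}. With $\xi=j(1,\lambda,1)$, formula (\ref{e: T}) defines a Whittaker eigendistribution $T\neq0$. It is an eigendistribution of the Laplace--Beltrami operator.

We may assume that $N$ fixes the function $t=x_0+x_\ell$. On each of the sets $t>0$ and $t<0$ we use the coordinates $\tau=1/|t|$ and $y=(x_1,\ldots,x_{\ell-1})/t$. The metric becomes $\tau^{-2}(dy^2-d\tau^2)$, and $N$ acts by translations in $y$. Hence on each of these sets
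$$T=e^{ik\cdot y}\,\tau^{(\ell-1)/2}\,u(|k|\tau),$$
where $k\neq0$ is determined by $\chi$ and $u$ solves a Bessel equation.

Suppose that $T$ is locally integrable. Then $u\neq0$ on at least one of the two sets. There, for $t\to0$,
$$|T|=|t|^{1-\ell/2}\Big(\big|c_+e^{i|k|/|t|}+c_-e^{-i|k|/|t|}\big|+O(|t|)\Big),\qquad(c_+,c_-)\neq(0,0).$$
Since $dt\neq0$ along $t=0$, this is not locally integrable for $\ell\geq4$, a contradiction.
\qed

\end{document}
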